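# Integral 2-varifolds with Willmore energy below $8\pi$ obey Plateau's laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local structure of an integral 2-varifold in $\mathbb R^n$ with square integrable mean curvature at every point of density less than two. Near such a point the support is bi-Lipschitz equivalent to its tangent cone, each sheet is a conformal $W^{2,2}$ image of a planar domain, and the sheets meet in threes along curves of class $H^{3/2}$. Hence every varifold of finite mass and Willmore energy below $8\pi$ is a finite complex of such sheets. This takes the regularity theorem of Rupp and Scharrer from $6\pi$ to $8\pi$, and the new threshold is sharp. Below $8\pi-\delta$, the total curvature and the number of vertices are bounded in terms of $n$ and $\delta$ alone.

## 1. Introduction

The Willmore energy of a surface in $\mathbb R^n$, $n\ge 3$, with mean curvature vector $H$ and area measure $\mu$ is
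$$\mathcal W(\mu)=\frac14\int|H|^2\,d\mu .$$
A closed surface has energy at least $4\pi$, and it is embedded if its energy is below $8\pi$ [LY]. The definition extends to integral 2-varifolds, which appear as limits of minimizing sequences in Simon's work [Si1]. Their regularity is a borderline question, because Allard's theorem [All] requires $H\in L^p$ with $p>2$. Bi and Zhou [BZ1] settled the case $p=2$ at points of density one.

Building on this, Rupp and Scharrer [RS, Theorem 1.1] showed that an integral 2-varifold with finite mass and $\mathcal W<6\pi$ is a closed surface with a conformal $W^{2,2}$ Lipschitz embedding; for $n=3$ see also [BZ2]. They reach $8\pi$ for curvature varifolds with square integrable second fundamental form and for varifolds induced by integral cycles. Both hypotheses exclude singular points. In general singular points do occur: the double and triple bubbles have energies $6\pi$ and $12\arccos(-1/3)<8\pi$ [RS, Section 6]. We prove that, up to $8\pi$, all singularities are of this polyhedral kind.

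Write $M=\operatorname{spt}\mu$, let $\Theta$ be the density of $\mu$, and put
$$S=\{\Theta\ge 3/2\},\qquad Z=\{\Theta>3/2\}.$$
A *Plateau cone* is a plane, or the cone over a finite connected net of geodesic arcs in $\mathbb S^{n-1}$ meeting in threes at $120^\circ$. Its *faces* are the open sectors over the arcs; a plane has one face. A *$Y$-cone* consists of three half-planes meeting at $120^\circ$ along a line, its *axis*.

We call $z\in M$ a *Plateau point* if each tangent cone $\mathbf C$ at $z$ is a Plateau cone and admits a bi-Lipschitz homeomorphism $\Phi$ from some $\mathbf C\cap B_\rho$ onto a neighbourhood of $z$ in $M$ such that:

- (P1) $\Phi(0)=z$, and $\Theta(\mu,\Phi(p))=\Theta(\mathbf C,p)$ for all $p$;
- (P2) for each face $F$, the sheet $\Phi(F\cap B_\rho)$ is the image of a planar domain $\Omega$ under a conformal bi-Lipschitz map in $W^{2,2}(\Omega;\mathbb R^n)$.

**Theorem 1.1.** *Let $\mu\neq0$ be an integral 2-varifold in $\mathbb R^n$ with $\mu(\mathbb R^n)<\infty$ and $\mathcal W(\mu)<8\pi$. Then $\mu=\mathcal H^2\llcorner M$, the set $M$ is compact and connected, and all its points are Plateau points. The set $Z$ is finite, and $S\setminus Z$ consists of finitely many arcs and closed curves whose arclength parametrizations are locally in $H^{3/2}$.*

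*The threshold is sharp. There is an integral 2-varifold in $\mathbb R^3$ with finite mass and energy exactly $8\pi$ whose support has infinite genus and infinite total curvature in every neighbourhood of one point.*

For $\mathcal W<6\pi$ the set $S$ is empty, which is the case treated in [RS]. For $n=3$, the cones that occur are the plane, the $Y$-cone and the tetrahedral cone [RS, Lemma 3.3]. By Bishop's characterization [Bis], the closed curves in $S\setminus Z$ are Weil–Petersson curves.

By (P2), the second fundamental form $A$ of the surface $M\setminus S$ is square integrable. In fact there is a uniform bound.

**Theorem 1.2.** *For $\delta>0$ there is $C(n,\delta)<\infty$ such that every integral 2-varifold in $\mathbb R^n$ with finite mass and $\mathcal W(\mu)\le 8\pi-\delta$ satisfies*
$$\#Z+\int_{M\setminus S}|A|^2\,d\mu\le C(n,\delta).$$

For varifolds induced by integral cycles this is [RS, Theorem 1.3], where it is derived from the large genus limit of Kuwert, Li and Schätzle [KLS]. Our proof uses neither the current nor that limit.

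Theorem 1.1 comes from a local result with no assumption on the size of the energy.

**Theorem 1.3.** *Let $\mu$ be an integral 2-varifold in an open subset of $\mathbb R^n$ with $H\in L^2_{\rm loc}(\mu)$. Then every $z\in M$ with $\Theta(z)<2$ is a Plateau point. If $\Theta(z)=3/2$, then near $z$ the set $S$ is a chord-arc curve with arclength parametrization in $H^{3/2}$.*

This is a critical-exponent counterpart of Taylor's theorem on soap films [Tay]. For varifolds, Simon [Si2] proved $C^{1,\alpha}$ regularity near a $Y$-cone. Colombo, Edelen and Spolaor [CES] did so near integrable polyhedral cones, for $H\in L^p$ with $p>2$. David, De Pauw and Toro [DPT] obtain bi-Hölder charts for sets that are close to the three soap film cones at all scales. None of these results yields bi-Lipschitz charts or $L^2$ curvature at a singular point when $p=2$. Theorem 1.3 also needs no integrability of the cone.

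The main step is the estimate of $A$ up to a triple junction, Proposition 4.5. Following Simon [Si2], we linearize over a $Y$-cone and use a parity argument to exclude gaps in $S$. For $p=2$ the resulting improvement does not give decay. We instead compare the curvature on Whitney balls with a slowly varying majorant built from $H$, in the spirit of Tao's frequency envelopes [Tao], and show that the majorant is square summable. The monotonicity formula then controls the curvature on long annuli. Counting such annuli, as in the neck decompositions of Cheeger and Naber [CN], gives Theorem 1.2. The charts are glued from those of [BZ1] and made conformal with the estimate of Müller and Šverák [MS].

Section 2 fixes notation, and Section 3 draws the consequences of density below two. Sections 4 and 5 contain the curvature estimates and the charts. The theorems are proved in Section 6, except for sharpness. Section 7 gives applications, including the classification at energy $6\pi$, and Section 8 gives the example for sharpness. The appendix states four results that we quote.

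## 2. Preliminaries

Throughout, $\mu$ is an integral 2-varifold in an open set $U\subset\mathbb R^n$ with $H\in L^2_{\rm loc}(\mu)$, so that
$$\int\operatorname{div}_\mu X\,d\mu=-\int\langle X,H\rangle\,d\mu\qquad\text{for }X\in C^1_c(U;\mathbb R^n).$$
We write $P$ for the projection onto the tangent plane, $v^\perp=P^\perp v=v-Pv$, and $d(y)=\operatorname{dist}(y,S)$. Balls $B_r(x)\subset\mathbb R^n$ and discs $D_r\subset\mathbb R^2$ are open. Constants depend only on $n$ unless stated otherwise.

For $\overline B_r(x)\subset U$ put
$$\begin{aligned}\vartheta(x,r)&=\frac{\mu(B_r(x))}{\pi r^2}+\frac1{16\pi}\int_{B_r(x)}|H|^2d\mu+\frac1{2\pi r^2}\int_{B_r(x)}\langle H,y-x\rangle\,d\mu\\&=\frac1\pi\int_{B_r(x)}\Big(\frac{r^2-|y-x|^2}{r^4}+\Big|\frac H4+\frac{y-x}{r^2}\Big|^2\Big)d\mu(y).\end{aligned}\tag{2.1}$$
The monotonicity formula [Si1], [KS, Appendix] reads
$$\vartheta(x,r)-\vartheta(x,s)=\frac1\pi\int_{B_r(x)\setminus B_s(x)}\Big|\frac H4+\frac{(y-x)^\perp}{|y-x|^2}\Big|^2d\mu(y),\qquad \vartheta(x,0+)=\Theta(x).\tag{2.2}$$
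The density is upper semicontinuous and at least $1$ on $M$. If $U=\mathbb R^n$ and the mass and energy are finite, then $M$ is compact and $\vartheta(x,r)\le\vartheta(x,\infty)=\mathcal W(\mu)/4\pi$. By the second line of (2.1), a bound on $\vartheta(x,2r)$ bounds both $r^{-2}\mu(B_r(x))$ and $\int_{B_r(x)}|H|^2d\mu$.

We write $\mu_k\Rightarrow\mu$ if $\mu_k\to\mu$ as varifolds and $\int_K|H_k|^2d\mu_k\to0$ for all compact $K$. Given local mass bounds and the second condition, Allard's compactness theorem provides such a subsequence, with a stationary integral limit. By (2.2), the supports then converge locally in Hausdorff distance, and $\limsup\Theta(\mu_k,x_k)\le\Theta(\mu,x)$ if $x_k\to x$.

Tangent cones are stationary integral cones, and their links are geodesic nets by [AA] and [RS, Lemma 3.2]. If the density is below $2$, the net has multiplicity one and only triple junctions. It is connected, since each component has length at least $2\pi$. So the cone is a Plateau cone.

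If its density is below $3/2$, it is a plane. If its density equals $3/2$, then by (2.2) it is invariant under translation along a singular ray, so it is a $Y$-cone. In particular $S$ is closed and $\Theta=1$ on $M\setminus S$.

A ball $B_r(y)$ with $y\in M$ is *$\eta$-flat* if the following holds after normalizing to $y=0$, $r=1$. There is a conformal $(1+\eta)$-bi-Lipschitz *chart* $f:D_2\to M\setminus S$ whose image contains $M\cap B_{3/2}$, with $\|f-\iota\|_{W^{2,2}}\le\eta$ for a linear isometric embedding $\iota$. Theorem A.1 gives:

**(F)** If $\mu_k\Rightarrow$ a plane of multiplicity one near $\overline B_{3r}(y)$ and $M_k\ni y_k\to y$, then $B_r(y_k)$ is $\eta_k$-flat with $\eta_k\to0$.

Thus charts cover $M\setminus S$. Their transition maps are holomorphic or antiholomorphic [RS, proof of Lemma 3.1]. If $f$ has conformal factor $e^w$, then
$$\Delta f=e^{2w}H\circ f,\qquad |A|\circ f=e^{-2w}|(D^2f)^\perp|.$$
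We set $A=0$ on $S$.

## 3. Density analysis

**Lemma 3.1.** *If $\mu_k\Rightarrow\mathbf C$ in an open set, where $\mathbf C$ is a Plateau cone, then $S_k$ converges there to the singular set $S_{\mathbf C}$, locally in Hausdorff distance.*

*Proof.* Limits of points of $S_k$ have density at least $3/2$. Conversely, suppose a ball centred on a singular ray misses $S_k$ for infinitely many $k$. In this ball $M_k$ is a Lipschitz surface of unit density, so it has no boundary mod 2. By Theorem A.2 the same holds for $\mathbf C$. This is false, since three faces meet along the ray. ∎

We call $B_r(x)\Subset U$ an *$\varepsilon$-junction ball* if $x\in S$, $\int_{B_r(x)}|H|^2d\mu\le\varepsilon$, and $\vartheta(x',s)\le\frac32+\varepsilon$ whenever $x'\in S$ and $B_s(x')\subset B_r(x)$. Smaller balls centred on $S$ inherit this property. Two facts follow from (2.2).

**(J1)** If $\mu_k\Rightarrow$ a $Y$-cone near $\overline B_{2r}(x)$ and $S_k\ni x_k\to x$, then $B_r(x_k)$ is an $\varepsilon_k$-junction ball with $\varepsilon_k\to0$. Indeed, $\vartheta_k(x',s)\le\vartheta_k(x',r)\le\frac32+o(1)$.

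**(J2)** If $B_R$ is an $\varepsilon_k$-junction ball for $\mu_k$ and $\varepsilon_k\to0$, then a subsequence satisfies $\mu_k\Rightarrow Y$ in $B_R$, for a $Y$-cone with axis through $0$. Indeed, the limit has density at least $3/2$ at $0$ and area ratios at most $3/2$, so it is a cone of density $3/2$.

**Lemma 3.2.** *For each small $\eta>0$ there is $\varepsilon>0$ such that the following hold whenever $B_{20r}(x)$ is an $\varepsilon$-junction ball.*

1. *There is a $Y$-cone $Y(x,r)$ with axis through $x$ such that, in $B_{10r}(x)$, the sets $M$ and $Y(x,r)$ are within distance $\eta r$ of each other, and so are $S$ and the axis.*
2. *If $y\in M$ and $d(y)=|y-x|=r$, then $W(y):=B_{d(y)/4}(y)$ is $\eta$-flat.*
3. *For $s\le r$, the set $S\cap B_r(x)$ is covered by $C(r/s)^{5/4}$ balls of radius $s$.*

*Proof.* Parts 1 and 2 follow by contradiction from (J2), Lemma 3.1 and (F). By part 1, $S\cap B_r(x)$ is covered by $300$ balls of radius $r/100$ centred on $S$. Iterate this and use $300\le100^{5/4}$. ∎

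For $\Lambda<2$, let $\mathcal C_\Lambda$ be the compact set of Plateau cones of density at most $\Lambda$.

**Lemma 3.3.**

1. *If $\mathbf C_k\to\mathbf C$ in $\mathcal C_\Lambda$, then for large $k$ the nets are isomorphic graphs, with converging vertices and edges.*
2. *There is $\kappa=\kappa(n,\Lambda)\in(0,10^{-4})$ such that each $\mathbf C\in\mathcal C_\Lambda$ agrees with a $Y$-cone in $B_{10^4\kappa|x|}(x)$ for $x\in S_{\mathbf C}\setminus\{0\}$, and with a plane in $B_{10\kappa\min\{d(y),|y|\}}(y)$ for $y\in\mathbf C\setminus S_{\mathbf C}$.*
3. *There is $\varepsilon_*(n)>0$ such that no Plateau cone has density in $(\frac32,\frac32+\varepsilon_*]$.*

*Proof.* Away from the vertices of the limit net, the convergence is smooth by Allard's theorem. By Lemma 3.1, each vertex $p$ is a limit of vertices $p_k$. Suppose $q_k\to p$ are further vertices, and rescale about $p_k$ by $|p_k-q_k|$. The singular sets then accumulate on two distinct parallel lines, contrary to (J1) and Lemma 3.2(1). So $p_k$ is the only vertex near $p$, and its three edges are the three arcs leaving a small ball about $p$. This proves part 1. Part 2 follows by compactness.

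If the densities decrease to $3/2$, the limit is a $Y$-cone. So the nets eventually have two vertices joined by three edges. Geodesics leaving a point at $120^\circ$ meet again only at its antipode. Hence these cones are $Y$-cones, which proves part 3. ∎

## 4. Curvature estimates

From now on $\eta$ is small, "flat" means $\eta$-flat, and $\varepsilon$ is small enough for Lemma 3.2.

### 4.1. Flat balls

**Lemma 4.1.** *Let $B_r(y)$ be flat and $a=\|A\|_{L^2(B_r(y))}$. Then $a\le C\eta$, and there is an orthogonal projection $\pi$ onto a plane with*
$$\sup_{p\in M\cap B_{r/2}(y)}|\pi^\perp(p-y)|+\|P-\pi\|_{L^2(B_{r/2}(y))}\le Car.\tag{4.1}$$
*Let $\pi'$ be the projection onto a plane $T'$ with $a+|\pi-\pi'|\le b$, where $b$ is small. If $\varphi\in C(T')$ is supported within distance $r/4$ of $\pi'y$, then*
$$\Big|\int_{B_{r/2}(y)}\varphi\circ\pi'\,d\mu-\int_{T'}\varphi\Big|\le Cb^2r^2\sup|\varphi|.\tag{4.2}$$

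*Proof.* Let $y=0$, $r=1$, and let $f$ be the chart. The unit 2-vector $\xi=e^{-2w}\partial_1f\wedge\partial_2f$ satisfies $|\nabla\xi|\le C|A|\circ f$. By the Sobolev–Poincaré inequality, $\|\xi-\xi_0\|_{L^4(D_{3/4})}\le Ca$ for some simple unit 2-vector $\xi_0$. Let $\pi$ project onto its plane. Then $|\nabla(\pi^\perp f)|\le C|\xi-\xi_0|$, and Morrey's inequality gives (4.1).

Orient $T'$ by the unit 2-vector $\xi'$ near $\xi_0$. The map $\pi'\circ f$ is uniformly close to an orientation preserving isometry, so it has degree one over $\operatorname{spt}\varphi$. Its Jacobian is $e^{2w}(1-\frac12|\xi-\xi'|^2)$. This gives (4.2). ∎

**Lemma 4.2.** *Let $\mu_k\Rightarrow T$ in an open set $O$, where $T$ is a linear plane of multiplicity one with projection $\pi$. Let $\pi_k\to\pi$ be projections and $0<a_k\to0$. Assume that for every compact $K\subset O$*
$$\sup_{y\in M_k\cap K}|\pi_k^\perp y|\le C_Ka_k,\qquad \|H_k\|_{L^2(K)}=o(a_k).$$
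*Then there are a subsequence and a harmonic map $u:T\cap O\to T^\perp$ such that, for every compact $K\subset O$:*

1. *$a_k^{-1}\pi_k^\perp y-u(\pi y)\to0$ uniformly on $M_k\cap K$;*
2. *$\|a_k^{-1}\pi_k^\perp P_k-Du(\pi y)\,\pi\|_{L^2(\mu_k\llcorner K)}\to0$;*
3. *$\limsup a_k^{-1}\|A_k\|_{L^2(K)}\le\|D^2u\|_{L^2(T\cap K)}$.*

*Proof.* The claims are local. By (F) there are charts $f_k$ on a fixed disc that converge in $W^{2,2}$ to an isometry. The functions $u_k=a_k^{-1}\pi_k^\perp f_k$ are bounded, and $\Delta u_k\to0$ in $L^2$. So a subsequence converges in $W^{2,2}_{\rm loc}$ to a harmonic map. This gives part 1. It also gives part 2, because $a_k^{-1}\pi_k^\perp P_k=e^{-2w_k}Du_k\,Df_k^{T}$.

For part 3, write $f_k=F_k+v_k$, with $F_k$ harmonic and $v_k=0$ on the boundary. Then $\|v_k\|_{W^{2,2}}=o(a_k)$ and $D^2F_k\to0$ locally uniformly. We have
$$|P_k^\perp D^2f_k|\le|D^2v_k|+|\pi_k^\perp D^2F_k|+|P_k^\perp\pi_k|\,|D^2F_k|.$$
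By part 2, the last term is $o(a_k)$ in $L^2_{\rm loc}$. Finally, $a_k^{-1}\pi_k^\perp D^2F_k\to D^2u$ locally uniformly. ∎

### 4.2. Junction balls

For $y\in M\setminus S$ with $W(y)$ flat, put $a(y)=\|A\|_{L^2(W(y))}$, and let $\pi_y$ be the projection from Lemma 4.1. A *chain* is a sequence of such points with $|y_{j+1}-y_j|\le d(y_j)/20$. Comparing (4.1) on consecutive balls gives
$$|\pi_{y_j}-\pi_{y_0}|\le C\sum_{i\le j}a(y_i),\qquad|\pi_{y_0}^\perp(y_{j+1}-y_j)|\le C\,d(y_j)\sum_{i\le j}a(y_i).\tag{4.3}$$
If $B_{1000r}(x)$ is a junction ball, define
$$E(x,r)=\sup\big\{(d(y)/r)^{1/4}a(y):y\in(M\setminus S)\cap B_{10r}(x)\big\}\le C\eta .$$

**Lemma 4.3.** *Let $B_{1000}$ be an $\varepsilon$-junction ball and $E=E(0,1)$. There are a unit vector $e$ and projections $\pi_1,\pi_2,\pi_3$ onto planes that contain $e$ and are $C\eta$-close to the planes of $Y(0,1)$, such that:*

1. *$\operatorname{dist}(x,\mathbb Re)+\sum_i|\pi_i^\perp x|\le CE$ for $x\in S\cap B_4$;*
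2. *if $x\in S\cap B_4$, $y\in(M\setminus S)\cap B_2$ and $|y-x|\le2d(y)$, then for some $i$*
$$|\pi_y-\pi_i|\le CE\,d(y)^{-1/4},\qquad|\pi_i^\perp(y-x)|\le CE\,d(y)^{3/4}.$$

*Proof.* Let $x\in S\cap B_4$ and $j\ge0$. On each half-plane of $Y(x,2^{-j})$ take the point at distance $2^{-j}$ from $x$ in the direction orthogonal to the axis. Choose $y^i_j(x)\in M$, $i=1,2,3$, within $\eta2^{-j}$ of these points.

By Lemma 3.2(1), segments in the half-planes can be followed by chains. So we can number the points such that chains with boundedly many members join $y_0^i(0)$ to $y_0^i(x)$ and $y^i_j(x)$ to $y^i_{j+1}(x)$. Along the latter, $d$ is comparable to $2^{-j}$, and hence $a\le CE2^{j/4}$. Let $\tilde\pi_i$ be the projection at $y_0^i(0)$. Since $y^i_j(x)\to x$, summing (4.3) gives
$$|\pi_{y_j^i(x)}-\tilde\pi_i|\le CE2^{j/4},\qquad|\tilde\pi_i^\perp(y^i_j(x)-x)|\le CE2^{-3j/4},\qquad|\tilde\pi_i^\perp x|\le CE .$$

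Choose $x_1\in S$ with $1\le|x_1|\le2$, and put $e=x_1/|x_1|$. Rotate each plane by an angle at most $CE$ so that it contains $e$. The three planes are uniformly transversal, so part 1 follows. A point $y$ as in part 2 is joined by a chain of bounded length to some $y^i_j(x)$ with $2^{-j}$ comparable to $d(y)$. This gives part 2. ∎

**Lemma 4.4.** *There is $C_0=C_0(n)$ such that for each $\theta\in(0,\frac14)$ there are $\varepsilon,C_\theta>0$ with the following property. If $B_{1000}$ is an $\varepsilon$-junction ball, $y\in M$ and $|y|=d(y)=\theta$, then*
$$a(y)\le C_0\theta\,E(0,1)+C_\theta h,\qquad\text{where }h^2=\int_{B_{10}}d^{1/2}|H|^2d\mu .$$

*Proof.* Otherwise there are $\mu_k$ and $y_k$ with $\varepsilon_k\to0$ and $a_k(y_k)>C_0\theta E_k+kh_k$. Since $a_k(y_k)\le\theta^{-1/4}E_k$, we have $h_k=o(E_k)$. Also $E_k\to0$.

After rotating and passing to a subsequence, the vector $e$ of Lemma 4.3 is fixed and
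$$\mu_k\Rightarrow\bigcup_{i=1}^3\{te+s\nu_i:t\in\mathbb R,\ s\ge0\},\qquad\nu_1+\nu_2+\nu_3=0 .$$
The plane of $\pi_{i,k}$ is spanned by $e$ and a unit vector $\nu_{i,k}\perp e$, with $\nu_{i,k}\to\nu_i$. Denote the limit projections by $\pi_i$.

Near a compact part of the $i$-th open half-plane, the index in Lemma 4.3(2) must be $i$ for large $k$. There $|\pi_{i,k}^\perp y|\le CE_k$. So Lemma 4.2, normalized by $E_k$, yields harmonic maps $u_i(t,s)$ on $D_2\cap\{s>0\}$ with $|u_i|\le C$. Write
$$u_i=\phi_iJ\nu_i+w_i,\qquad V=u_1+u_2+u_3,$$
where $J$ is the rotation by $90^\circ$ in the plane spanned by the $\nu_i$, and $w_i$ is orthogonal to that plane and to $e$.

*Step 1: Dirichlet conditions.* Fix $|t|<1$ and choose $x_k\in S_k$ with $x_k\to te$. By Lemma 4.3(1), a subsequence of $E_k^{-1}(x_k-\langle x_k,e\rangle e)$ converges to some $\xi$. By Lemma 4.3(2),
$$|u_i(t,s)-\pi_i^\perp\xi|\le Cs^{3/4}\qquad(0<s<1).$$
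As $\sum_iJ\nu_i=0$, the functions $\sum_i\phi_i$ and $w_i-w_j$ are $O(s^{3/4})$, uniformly in $t$.

*Step 2: a Neumann condition.* Let $\zeta\in C_c^\infty(D_1)$ satisfy $\zeta_s=0$ for $|s|\le2\sigma_0$ and $\int\zeta(t,0)\,dt=0$. We claim that
$$\int_{s>0}V\Delta\zeta=0.\tag{4.4}$$
Fix a unit vector $v\perp e$. Put $s_k(y)=\max_i\langle y,\nu_{i,k}\rangle$ and $\varphi_k(y)=\zeta(\langle y,e\rangle,s_k(y))$. For large $k$, the function $\varphi_k$ is smooth near $M_k\cap B_2$ and vanishes on $M_k\cap B_2\setminus B_{3/2}$.

Lemma 3.2(3) gives $\mu_k(B_2\cap\{d\le s\})\le Cs^{3/4}$, so $\int_{B_2}d^{-1/2}d\mu_k\le C$. By the first variation formula and the Cauchy–Schwarz inequality,
$$\int_{B_2}\langle P_k\nabla\varphi_k,v\rangle\,d\mu_k=O(h_k)=o(E_k).\tag{4.5}$$
We split the integral at $s_k=\sigma$, where $0<\sigma\le\sigma_0$.

Where $s_k\le\sigma$, we have $d\le2\sigma$ and $\nabla\varphi_k=\zeta_te$. So the integrand is bounded by $C_\zeta|P_k^\perp e|$. The part of $M_k\cap B_2$ where $d$ is comparable to $2^{-j}$ is covered by $C2^{5j/4}$ balls $B_{d(y)/8}(y)$. Each contributes at most $C_\zeta E_k2^{j/4}2^{-2j}$, by (4.1) and Lemma 4.3(2). The total is at most $C_\zeta E_k\sigma^{1/2}$.

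Where $s_k>\sigma$, there are three separate sheets. On the $i$-th, $\nabla\varphi_k=\zeta_te+\zeta_s\nu_{i,k}$ and $v=\langle v,\nu_{i,k}\rangle\nu_{i,k}+\pi_{i,k}^\perp v$. Both $\nabla\varphi_k$ and $\nu_{i,k}$ lie in the plane of $\pi_{i,k}$, so
$$\langle P_k\nabla\varphi_k,\nu_{i,k}\rangle=\zeta_s+O(|P_k-\pi_{i,k}|^2).$$
By (4.1), (4.2) and a partition of unity, the integral of this over the sheet is $\int_{s>0}\zeta_s+O(E_k^2)$. This is $O(E_k^2)$, because $\int\zeta(t,0)\,dt=0$. By Lemma 4.2(2), the integral of $E_k^{-1}\langle P_k\nabla\varphi_k,\pi_{i,k}^\perp v\rangle$ converges to
$$\int_{s>\sigma}\nabla\zeta\cdot\nabla\langle u_i,v\rangle=-\int_{s>\sigma}\langle u_i,v\rangle\Delta\zeta .$$
Divide (4.5) by $E_k$, and let first $k\to\infty$ and then $\sigma\to0$. Since $V\perp e$, this proves (4.4).

*Step 3: reflection.* Let $\chi\in C_c^\infty(D_1)$ be even in $s$. Let $\beta$ be an even cutoff function equal to $1$ near $0$, and put
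$$\chi_\sigma(t,s)=\beta(s/\sigma)\chi(t,0)+(1-\beta(s/\sigma))\chi(t,s).$$
Then (4.4) applies to $\zeta=\partial_t\chi_\sigma$. As $\sigma\to0$, the functions $\Delta\partial_t\chi_\sigma$ stay bounded and converge a.e. to $\Delta\partial_t\chi$. Thus the $t$-derivative of the even extension of $V$ is a harmonic distribution on $D_1$.

Since $|V|\le C$ and $V_{ss}=-V_{tt}$ for $s>0$, we get $|D^2V|\le C$ on $D_{1/2}\cap\{s>0\}$. By Step 1 and odd reflection, the same bound holds for $\sum_i\phi_i$ and $w_i-w_j$. These quantities and $V$ determine the $u_i$ linearly. Hence $|D^2u_i|\le C_0(n)$ on $D_{1/2}\cap\{s>0\}$, which defines $C_0$.

We may assume $y_k\to\theta\nu_i$, so that $W(y_k)\subset B_{\theta/3}(\theta\nu_i)$. Lemma 4.2(3) gives $\limsup a_k(y_k)/E_k\le\sqrt\pi\,C_0\theta/3$. This is a contradiction. ∎

**Proposition 4.5.** *There are $\varepsilon,C>0$ such that if $B_{1000r}(x)$ is an $\varepsilon$-junction ball, then $\int_{B_r(x)}|A|^2d\mu\le1$ and, for $0<\sigma\le1$,*
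$$\int_{B_r(x)\cap\{d\le\sigma r\}}|A|^2d\mu\le C\sigma^{1/4}\int_{B_{3r}(x)}|A|^2d\mu+C\int_{B_{3r}(x)}|H|^2d\mu.\tag{4.6}$$

*Proof.* Normalize to $B_r(x)=B_1$. Let $b$ be the supremum of $a$ on $(M\setminus S)\cap B_2$. Then $b\le C\eta$ and $b^2\le\int_{B_3}|A|^2d\mu$. For $\lambda>0$ and $y\in(M\setminus S)\cap B_2$ put
$$g(y)^2=\int_{B_2}\frac{d(y)^{3/2}\,d(p)^{1/2}}{(d(y)+|p-y|)^2}\,|H(p)|^2\,d\mu(p),\qquad\omega(y)=g(y)+b\Big(\frac{d(y)}{2-|y|}\Big)^{3/4}+\lambda .$$
The number $Q=\sup a/\omega$ is at most $b/\lambda$, so it is finite.

*Step 1: $Q\le C$.* Fix $y$, let $x\in S$ be a nearest point, and put $r=d(y)/\theta$. If $r\ge(2-|y|)/100$, then $a(y)\le b\le C_\theta\,\omega(y)$.

Otherwise $B_{10r}(x)\subset B_2$. For $y'\in(M\setminus S)\cap B_{10r}(x)$ we have $d(y')\le10r$ and $2-|y'|\ge(2-|y|)/2$. Moreover, for all $p$,
$$d(y)+|p-y|\le\frac{12r}{d(y')}\big(d(y')+|p-y'|\big).$$
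It follows that $(d(y')/r)^{1/4}\omega(y')\le C\theta^{-3/4}\omega(y)$. Therefore $E(x,r)\le C\theta^{-3/4}Q\,\omega(y)$. Also
$$r^{-1/2}\int_{B_{10r}(x)}d^{1/2}|H|^2d\mu\le C\theta^{-3/2}g(y)^2 .$$
Lemma 4.4, rescaled to $B_r(x)$, now gives $a(y)\le(CC_0\theta^{1/4}Q+C_\theta)\,\omega(y)$.

Fix $\theta$ with $CC_0\theta^{1/4}\le\frac12$; this also fixes $\varepsilon$. Then $Q\le2C_\theta$. Letting $\lambda\to0$, we obtain
$$a(y)^2\le Cg(y)^2+Cb^2d(y)^{3/2}\qquad\text{for }y\in(M\setminus S)\cap B_1 .$$

*Step 2: summation.* Cover $(M\setminus S)\cap B_1\cap\{d\le\sigma\}$ by balls $W(y_l)$ centred in this set, whose fifths are disjoint. Write $d_l=d(y_l)$. By Lemma 3.2(3), for $s\le D\le4$ and any $p$, at most $C(D/s)^{5/4}$ centres satisfy $s/2<d_l\le s$ and $|y_l-p|\le D$. Hence $\sum_ld_l^{3/2}\le C\sigma^{1/4}$.

Since $d_l+|p-y_l|\ge\max\{d_l,d(p)\}$, summing over dyadic $D$ and then over dyadic $s$ gives
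$$\sum_l\frac{d_l^{3/2}}{(d_l+|p-y_l|)^2}\le C\sum_{s\text{ dyadic}}\frac{s^{1/4}}{\max\{s,d(p)\}^{3/4}}\le C\,d(p)^{-1/2}.$$
Thus $\sum_lg(y_l)^2\le C\int_{B_2}|H|^2d\mu$, and the left side of (4.6) is at most
$$C\sigma^{1/4}b^2+C\int_{B_2}|H|^2d\mu .$$
This proves (4.6). Taking $\sigma=1$ and decreasing $\varepsilon$ proves the first claim. ∎

### 4.3. Necks

Put $G_z(y)=|H(y)|^2+|y-z|^{-4}|(y-z)^\perp|^2$.

**Proposition 4.6.** *For $\Lambda<2$ there are $\varepsilon,C>0$, depending on $n$ and $\Lambda$, with the following property. Suppose $0<r<R$, $\overline B_{R/\varepsilon}(z)\subset U$, and*
$$\vartheta(z,R/\varepsilon)\le\Lambda,\qquad\int_{B_{R/\varepsilon}(z)\setminus B_{\varepsilon r}(z)}G_z\,d\mu\le\varepsilon .$$
*Then $B_R(z)\setminus B_r(z)$ does not meet $Z$, and $\int_{B_R(z)\setminus B_r(z)}|A|^2d\mu\le C$.*

*Proof.* Let $z=0$. Consider a sequence of such varifolds with $\varepsilon_k\to0$, each rescaled so that a radius in $[r_k/4,4R_k]$ becomes $1$. By (2.1), $\mu_k(B_s)\le Cs^2$ and $\int_{B_s}|H_k|^2d\mu_k\le C$ for each fixed $s$ and large $k$. So a subsequence converges in the sense of $\Rightarrow$ on $\mathbb R^n\setminus\{0\}$.

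The limit is stationary across $0$ by the mass bound. It satisfies $y^\perp=0$, so it is a cone. Since $\int_{B_1}|H_k||y|\,d\mu_k\to0$, its density is at most $\Lambda$. Thus it is zero or belongs to $\mathcal C_\Lambda$.

Fix $\sigma,\beta\in(0,\frac12)$. We claim that for small $\varepsilon$ the following hold at all $y\in M$ with $r/4\le|y|\le4R$.

- (a) If $y\in S$, then $B_{1000\kappa|y|}(y)$ is a junction ball, with a constant below $\varepsilon_*$ and small enough for Proposition 4.5.
- (b) If $d(y)\ge\sigma\kappa|y|$ and $\rho=\sigma\kappa^2|y|$, then $B_\rho(y)$ is flat and
$$\int_{B_{\rho/4}(y)}|A|^2d\mu\le\beta\int_{B_\rho(y)}|A|^2d\mu+C_{\sigma,\beta}\int_{B_\rho(y)}G_0\,d\mu .$$

Statement (a) and the flatness in (b) follow from Lemmas 3.1 and 3.3, (J1) and (F).

Suppose the inequality in (b) fails along a sequence with $\varepsilon_k\to0$ and constants tending to infinity. Normalize $B_\rho(y)$ to $B_1$. The centres of the necks become points $z_k$, and we may assume $z_k\to z_\infty$. With $a_k=\|A_k\|_{L^2(B_1)}\to0$, both $H_k$ and $P_k^\perp(p-z_k)$ are $o(a_k)$ in $L^2(B_1)$.

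Lemmas 4.1 and 4.2 give projections $\pi_k\to\pi$ and a harmonic map $u$ on a disc of radius $1/2$. Apply $a_k^{-1}\pi_k^\perp$ to $P_k^\perp(p-z_k)=p-z_k-P_k(p-z_k)$. We find that $a_k^{-1}\pi_k^\perp z_k$ is bounded, and in the limit
$$u(p)-Du(p)(p-\pi z_\infty)=\text{const}.$$
Differentiating gives $D^2u(p)(p-\pi z_\infty)=0$. A trace-free symmetric $2\times2$ matrix with nontrivial kernel is zero, so $D^2u=0$. By Lemma 4.2(3), $\|A_k\|_{L^2(B_{1/4})}=o(a_k)$. This contradiction proves (b).

By (a) and Lemma 3.3(3), the annulus misses $Z$. Let $I$ and $I^+$ be the integrals of $|A|^2$ over $B_R\setminus B_r$ and $B_{2R}\setminus B_{r/2}$. Each dyadic annulus in this range is covered by boundedly many flat balls and balls as in Proposition 4.5. Hence $I^+$ is finite, and $I^+\le I+C(n,\Lambda,\sigma)$.

Cover the part of $M\cap B_R\setminus B_r$ where $d(y)\le\sigma\kappa|y|$ by sets $B_{\kappa|x|}(x)\cap\{d\le2\sigma\kappa|x|\}$ with $x\in S$. Cover the rest by balls $B_{\rho/4}(y)$ as in (b). By Vitali's lemma, we can arrange that the fourfold enlarged balls of each family have overlap at most $C(n)$. Summing (4.6) and (b) gives
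$$I\le C(n)(\sigma^{1/4}+\beta)I^++C_{\sigma,\beta}\,\varepsilon .$$
Choose $\sigma$ and $\beta$ so that the coefficient of $I^+$ is at most $\frac12$, and absorb. ∎

If $\Theta(z)<2$, then $G_z$ is integrable near $z$ by (2.2). So Proposition 4.6 applies for small $R$ and all $r<R$. Therefore
$$Z\cap B_R(z)\subset\{z\}\quad\text{and}\quad\int_{B_R(z)}|A|^2d\mu<\infty\qquad\text{for small }R.\tag{4.7}$$

## 5. Local parametrizations

### 5.1. The junction curves

The next proof uses the bisection idea behind Jones's travelling salesman theorem [Jon].

**Lemma 5.1.** *There are $L,\varepsilon>0$ such that if $B_{Lr}(x)$ is an $\varepsilon$-junction ball, then $S\cap B_r(x)$ lies in a chord-arc curve contained in $S$. Its arclength parametrization $\gamma$ is in $H^{3/2}$. A subarc with endpoints $p,q$, length $\ell$ and chord $s=|p-q|$ satisfies*
$$\ell-s\le Cs^{1/2}\int_{B_{Cs}(p)}d^{1/2}|A|^2d\mu\le Cs\int_{B_{Cs}(p)}|A|^2d\mu.\tag{5.1}$$

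*Proof.* Apply Lemma 3.2(1) and Theorem A.3 at every scale. Then $S\cap B_r(x)$ lies in an arc in $S$, and each subarc has diameter at most $C$ times its chord.

Choose $m$ on the given subarc with $|m-p|=|m-q|$. Lemma 4.3(1), at a scale comparable to $s$, places $m$ and $q$ within $CsE$ of a line through $p$. Here $E\le C\eta$ and
$$E^2\le Cs^{-1/2}\int_{B_{Cs}(p)}d^{1/2}|A|^2d\mu .$$
Hence $|m-p|\le0.6\,s$ and $|p-m|+|m-q|-s\le CsE^2$.

Repeat the bisection. The inscribed polygons have mesh tending to zero, so
$$\ell-s\le C\sum_Js_J^{1/2}\int_{B_{Cs_J}(p_J)}d^{1/2}|A|^2d\mu,$$
summed over all subarcs $J$ produced, with chords $s_J$ and initial points $p_J$. Among those with $s_J\in(t/2,t]$, nested families have bounded size. Those with disjoint interiors have initial points at least $t/C$ apart. So the corresponding balls have bounded overlap. Summing over dyadic $t$ gives (5.1). With Proposition 4.5, this shows that the arc is chord-arc.

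For a parameter interval $I$ with initial point $p_I$, length $\ell_I$ and chord $s_I$, we have
$$\iint_{I\times I}|\gamma'(t)-\gamma'(t')|^2\,dt\,dt'=2(\ell_I^2-s_I^2).$$
Sum over the intervals $I$ that are unions of two adjacent dyadic intervals of equal length. By (5.1),
$$\iint\frac{|\gamma'(t)-\gamma'(t')|^2}{|t-t'|^2}\,dt\,dt'\le C\sum_I\ell_I^{-1/2}\int_{B_{C\ell_I}(p_I)}d^{1/2}|A|^2d\mu\le C\int_{B_{Cr}(x)}|A|^2d\mu .$$
The last step holds because a point $y$ lies in boundedly many of these balls at each scale, and only if $\ell_I\ge d(y)/C$. So $\gamma'\in H^{1/2}$. ∎

### 5.2. Bi-Lipschitz charts

**Proposition 5.2.** *Let $z\in S$ with $\Theta(z)<2$, and let $\mathbf C$ be a tangent cone at $z$. Then there is a bi-Lipschitz homeomorphism $\Phi$ from some $\mathbf C\cap B_\rho$ onto a neighbourhood of $z$ in $M$ that satisfies* (P1).

*Proof.* Let $z=0$, and take $\kappa$ from Lemma 3.3 with $\Lambda=\Theta(0)$. We work near $0$, and $o(1)$ refers to approach to $0$. Constants may depend on $z$.

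*Step 1: the singular set.* For small $r$ choose a tangent cone $\mathbf C_r$ whose distance from the rescaling of $\mu$ by $1/r$ tends to zero, in a metric for varifold convergence. The cones at comparable radii are close. So Lemma 3.3(1) identifies all their nets with that of $\mathbf C$.

For $x\in S\setminus\{0\}$, the ball $B_{1000\kappa|x|}(x)$ is an $o(1)$-junction ball by (J1). By Lemmas 3.1 and 5.1, the set $S$ consists of arcs $\gamma_v$ starting at $0$, one for each vertex $v$ of the net. At each scale $r$, the arc $\gamma_v$ follows the corresponding ray of $\mathbf C_r$. Parametrize by arclength. Then (5.1) and (4.7), summed over dyadic annuli, give
$$|\gamma_v(t)-\gamma_v(t')|=(1+o(1))|t-t'|,\qquad|\gamma_v(t)-\gamma_{v'}(t')|\ge c(t+t')\quad(v\ne v').\tag{5.2}$$
For $y\in M\setminus S$, the ball $B_{\kappa d(y)}(y)$ is $o(1)$-flat. Along sequences with $d(y)/|y|\to0$ this follows from (J2) and (F). Otherwise it follows from Lemma 3.3(2) and (F).

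*Step 2: labelling the sheets.* Let $x\in S\setminus\{0\}$. For $\kappa|x|\le r\le4\kappa|x|$, each half-plane of $Y(x,r)$ is close to one face of $\mathbf C_{|x|}$. Label it by the corresponding face of $\mathbf C$. For smaller $r$, each half-plane of $Y(x,r)$ inherits the label of the nearest half-plane of $Y(x,2r)$.

If $|x-x'|\le4r$ and $r/2\le r'\le2r$, then nearest half-planes of $Y(x,r)$ and $Y(x',r')$ have equal labels. This is clear at the top scales. It passes from $(2r,2r')$ to $(r,r')$ because all four cones are $o(r)$-close near $x$.

Now let $y\in M\setminus S$. If $d(y)\ge\kappa|y|$, label $y$ by the nearest face of $\mathbf C_{|y|}$. Otherwise label it by the nearest half-plane of $Y(x,d(y))$, where $x\in S$ is a point nearest to $y$. By the consistency just shown, the label is constant on $M\cap B_{3\kappa d(y)}(y)$.

*Step 3: rough coordinates.* Fix a face $F$. Its edge has distinct endpoints $v,v'$, since a geodesic loop would close up at $180^\circ$. For dyadic $r$, let $\ell(r)$ be the length of this edge in $\mathbf C_r$, and interpolate linearly in $\log r$. Then $\ell$ stays in a compact subset of $(0,2\pi)$, and $r\ell'(r)\to0$. Put
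$$\Omega_F=\{re^{i\theta}:0<\theta<\ell(r)\}\subset\mathbb C .$$
For $y$ with label $F$, define $\psi(y)\in\mathbb C$ as follows.

- If $d(y)\ge\kappa|y|$, put $\psi(y)=|y|e^{i\theta}$. Here $\theta$ is the arclength from $v$, along the edge in $\mathbf C_{|y|}$, to the point of that edge nearest to $y/|y|$.
- If $d(y)<\kappa|y|$, choose a point of $S$ nearest to $y$. If it is $\gamma_v(t)$, put $\psi(y)=t+i\,d(y)$. If it is $\gamma_{v'}(t)$, put $\psi(y)=e^{i\ell(t)}(t-i\,d(y))$.

The map $\psi$ need not be continuous. We claim that if $f:D_{2\kappa d(y)}\to M$ is the chart of $B_{\kappa d(y)}(y)$, then $\psi\circ f$ is uniformly within $o(d(y))$ of a Euclidean isometry. We also claim that
$$\psi(y)\in\Omega_F,\qquad\operatorname{dist}(\psi(y),\partial\Omega_F)\ge(1-o(1))\,d(y),\qquad|\psi(y)|=(1+o(1))|y|.\tag{5.3}$$

It suffices to check this along subsequences of any sequence $y_k\to0$. Suppose first that $d(y_k)/|y_k|\to0$. Rescaled about $y_k$ by $d(y_k)$, the varifold converges to a $Y$-cone. By (5.2), the rescaled functions $t$ and $d$, with $t$ recentred, converge to Cartesian coordinates on the relevant half-plane. Since $t\ell'(t)\to0$, the factor $e^{i\ell(t)}$ becomes a constant rotation and $\partial\Omega_F$ becomes a line.

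Suppose next that $d(y_k)/|y_k|$ stays away from zero. Rescaled about $0$ by $|y_k|$, the varifold converges to a tangent cone. All three formulas converge to the same isometry from its face onto a planar sector. The claims hold in both cases.

*Step 4: smoothing.* Choose points $y_j$ with label $F$, and put $r_j=\kappa d(y_j)$, such that the balls $B_{r_j/2}(y_j)$ cover the points with that label and the balls $B_{r_j/10}(y_j)$ are disjoint. Let $f_j$ be the charts and $L_j$ the isometries from Step 3. Put $\psi_j=L_j\circ f_j^{-1}$. Take a partition of unity $\chi_j$, supported in $f_j(D_{r_j})$, with Lipschitz constants $C/r_j$. Define
$$\Psi_F=\sum_j\chi_j\psi_j .$$

Suppose $f_j(D_{r_j})$ meets $f_k(D_{r_k})$. Then $(\psi_j-\psi_k)\circ f_k$ is harmonic in an $r_k/5$-neighbourhood of the overlap, since the transition maps are holomorphic or antiholomorphic. Its size there is $o(r_k)$. So its gradient on the overlap is $o(1)$.

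Consequently $\Psi_F\circ f_k-L_k=\sum_j(\chi_j(\psi_j-\psi_k))\circ f_k$ has Lipschitz constant $o(1)$ on $D_{r_k}$. Thus $\Psi_F=\psi+o(d)$, and $\Psi_F$ is $(1+o(1))$-bi-Lipschitz on each set $M\cap B_{\kappa d(y)/4}(y)$. By (5.3), it maps into $\Omega_F$.

*Step 5: conclusion.* Map $\overline\Omega_F$ onto $\overline F$ by preserving the radius and rescaling the angle linearly on each circle. Near $0$ this is bi-Lipschitz. Compose it with $\Psi_F$, do this for every face, and set $\Psi(\gamma_v(t))=tv$. We obtain a map $\Psi$ into $\mathbf C$ with $|\Psi(y)|=(1+o(1))|y|$ and the following properties.

- It is Lipschitz on $S$, by (5.2).
- It is uniformly bi-Lipschitz on the sets $M\cap B_{\kappa d(y)/4}(y)$, and maps them into open faces.
- For each $y\notin S$ there is $x\in S$ with $|x-y|+|\Psi(x)-\Psi(y)|\le Cd(y)$. Take the nearest point chosen in Step 3 if $d(y)<\kappa|y|$, and $x=0$ otherwise.

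Hence $\Psi$ is Lipschitz. Use the second property for pairs with $|y-y'|<\frac\kappa4\max\{d(y),d(y')\}$, and the other two for the remaining pairs.

For small $\rho$, the map $\Psi:\Psi^{-1}(B_\rho)\to\mathbf C\cap B_\rho$ is proper. It is bijective over $S_{\mathbf C}$. Over each sector $F\cap B_\rho$ it is a local homeomorphism, hence a covering, and this covering is nonempty.

Let $p$ be a point near $0$ on the bisector of $F$. By Step 3, all preimages of $p$ satisfy $d\ge c|p|$ and lie within $o(|p|)$ of one another. By local injectivity there is only one. So $\Psi$ is a homeomorphism.

Its inverse $\Phi$ is continuous, and locally Lipschitz on the faces with a uniform constant. Any two points of $\mathbf C\cap B_\rho$ are joined, through finitely many segments in closed faces, by a path of length at most $C$ times their distance. So $\Phi$ is Lipschitz. Property (P1) follows from (4.7). ∎

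### 5.3. Conformal coordinates on the sheets

**Proposition 5.3.** *For small $\rho$, the map in Proposition 5.2 also satisfies* (P2).

*Proof.* Fix a face $F$. The surface $N=\Phi(F\cap B_\rho)$ is quasiconformally equivalent to a bounded sector. So there is a conformal homeomorphism $f:D_1\to N$. It lies in $W^{2,2}_{\rm loc}$, and its conformal factor $e^u$ has $u\in L^\infty_{\rm loc}$.

By (4.7), $\int_N|A|^2d\mu\to0$ as $\rho\to0$. Theorem A.4 gives $v$ such that $u-v$ is harmonic and $\|v\|_{L^\infty}+\|\nabla v\|_{L^2}=o(1)$. Choose a holomorphic $g$ on $D_1$ with $|g'|=e^{u-v}$. Then $\Xi=g\circ f^{-1}:N\to\mathbb C$ is conformal and multiplies lengths by $e^{-v}=1+o(1)$. As $N$ is a bi-Lipschitz image of a sector, $\Xi$ is Lipschitz, uniformly in $\rho$.

We claim that $|\Xi(y)-\Xi(y')|\ge\frac12|y-y'|$ on $N$ for small $\rho$. Otherwise take $\rho_k\to0$ and offending pairs. Rescale the sector, $N$ and $\mathbb C$ by $|y_k-y_k'|$, about $\Phi^{-1}(y_k)$, $y_k$ and $\Xi_k(y_k)$ respectively.

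The sectors subconverge to the closure of a connected open planar set $O$. The maps $\Phi$ and $\Xi_k\circ\Phi$ subconverge on $\overline O$ to a bi-Lipschitz map $\Phi_\infty$ and a Lipschitz map $\Xi_\infty$. Near each point of $O$ we have $o(1)$-flat charts. In these, $\Xi_k$ is holomorphic or antiholomorphic, with derivative of modulus $1+o(1)$.

So $\Phi_\infty(O)$ is locally planar, and $\Xi_\infty\circ\Phi_\infty^{-1}$ is locally a Euclidean isometry. By connectedness, one plane and one isometry serve on all of $O$, and by continuity on $\overline O$. This contradicts the choice of the pairs.

Thus $\Xi^{-1}:\Xi(N)\to N$ is conformal and bi-Lipschitz, with conformal factor $e^w$, $w=v\circ g^{-1}$. The tangential part of its Hessian is bounded by $C|\nabla w|$, and the normal part by $C|A|$. Both are square integrable, the former by conformal invariance of the Dirichlet integral. ∎

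## 6. Proof of the main results

*Proof of Theorem 1.3.* If $z\notin S$, a chart of a flat ball about $z$ gives the claim. If $z\in S$, apply Propositions 5.2 and 5.3. If $\Theta(z)=3/2$, all tangent cones at $z$ are $Y$-cones. So small balls about $z$ are junction balls by (J1), and Lemma 5.1 applies. ∎

*Proof of Theorem 1.1.* We have $\Theta\le\mathcal W(\mu)/4\pi<2$. So the multiplicity is one almost everywhere, and Theorem 1.3 applies at every point of the compact set $M$. Each component of $M$ carries energy at least $4\pi$, so $M$ is connected. Finitely many charts $\Phi$ cover $M$. In each, $S$ is a finite union of arcs from the centre, and only the centre can lie in $Z$. This gives the remaining statements. Sharpness is shown in Section 8. ∎

*Proof of Theorem 1.2.* We may assume $\mu\ne0$. By (4.7) and compactness, the measure
$$\nu=|A|^2\mu+\sum_{z\in Z}\delta_z$$
is finite. Take $\varepsilon$ from Proposition 4.6 with $\Lambda=2-\delta/4\pi$. By (2.2), $\int G_z\,d\mu\le C_1$ for all $z$, where $C_1$ is an absolute constant. Fix an integer $m>C_1/\varepsilon$.

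Choose $c\le\frac12$ so that every closed ball is covered by at most $1/c$ closed balls whose radius is smaller by the factor $\varepsilon^2/6$. Put $t_j=c^j\nu(\mathbb R^n)$. It suffices to bound $t_{2m}$, so assume $t_{2m}>1$.

Let $X_0=M$, contained in a closed ball of radius $r_0$. For $j=1,\dots,2m$, choose a closed ball $B^j$ of least radius $r_j$ with $\nu(X_{j-1}\cap B^j)\ge t_j$, and put $X_j=X_{j-1}\cap B^j$. Points have $\nu$-measure at most $1$, so $r_j>0$. By the choice of $c$, we have $r_j\le\varepsilon^2r_{j-1}/6$.

Pick $z\in X_{2m}$. Then $X_{j-1}\subset B_{3r_{j-1}}(z)$. By minimality, $\nu(X_{j-1}\cap B_{r_j/2}(z))<t_j$. Therefore
$$\nu\big(B_{3r_{j-1}}(z)\setminus B_{r_j/2}(z)\big)\ge t_{j-1}-t_j\ge t_{2m}.$$
The $m$ annuli $B_{3r_{j-1}/\varepsilon}(z)\setminus B_{\varepsilon r_j/2}(z)$ with $j=2,4,\dots,2m$ are disjoint. On one of them, the integral of $G_z$ is at most $\varepsilon$. Proposition 4.6 then bounds the left side above for this $j$ by $C(n,\delta)$. Hence $t_{2m}\le C(n,\delta)$. ∎

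## 7. Applications

### 7.1. The energy level $6\pi$

**Corollary 7.1.** *Let $\mu\ne0$ be an integral 2-varifold in $\mathbb R^n$ with finite mass and $\mathcal W(\mu)\le6\pi$. Then either $\mu$ is induced by a conformal $W^{2,2}$ Lipschitz embedding of a closed surface, or it is a Möbius image of a $Y$-cone.*

*Proof.* If $S=\emptyset$, use [RS, Lemma 3.1]. Otherwise $\mathcal W(\mu)=6\pi$, and by Theorem 1.1 there are two points of density $3/2$. Let one of them be $0$. Then (2.2) gives $H+4y^\perp/|y|^2=0$ almost everywhere.

Under the inversion $y\mapsto y/|y|^2$, the new mean curvature has length $|y|^2\,\big|H+4y^\perp/|y|^2\big|$. So the inverted varifold is stationary. It has density $3/2$ at infinity, because $\Theta(0)=3/2$. It also has density $3/2$ at the image of the second point. By (2.2) it is a cone about that point, hence a $Y$-cone. ∎

### 7.2. Cycles mod 2

**Corollary 7.2.** *Let $\mu\ne0$ be an integral 2-varifold in $\mathbb R^n$ with finite mass, no boundary mod 2, and $\mathcal W(\mu)\le8\pi-\delta$. Then $\mu$ is induced by a conformal $W^{2,2}$ Lipschitz embedding of a closed surface $\Sigma$, orientable or not, with $|\chi(\Sigma)|\le C(n,\delta)$.*

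*Proof.* By Theorem A.2, the tangent cones have no boundary mod 2, so they are planes. Thus $S=\emptyset$, and [RS, Lemma 3.1] applies. The Gauss–Bonnet formula [KL, Section 2], applied on the orientable double cover if necessary, gives
$$4\pi\chi(\Sigma)=4\mathcal W(\mu)-\int|A|^2d\mu .$$
Now use Theorem 1.2. ∎

## 8. An example at energy $8\pi$

Let $\Sigma\subset\mathbb R^3$ be a translate of Scherk's surface $\{\sin x_3=\sinh x_1\sinh x_2\}$ that misses the origin. It is a properly embedded, singly periodic minimal surface of infinite genus, and $\mathcal H^2(\Sigma\cap B_R)/\pi R^2\to2$ as $R\to\infty$. Let $\mu_0$ be the area measure of its image under $y\mapsto y/|y|^2$.

Then $\mu_0$ has compact support, and
$$\mu_0(B_r)=\int_{\Sigma\cap\{|y|>1/r\}}|y|^{-4}\,d\mathcal H^2\le Cr^2 .$$
By the inversion formula for $H$ and by (2.2) for $\Sigma$,
$$\mathcal W(\mu_0)=4\int_\Sigma\frac{|y^\perp|^2}{|y|^4}\,d\mathcal H^2=8\pi .$$
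The first variation formula extends across $0$, since a cutoff at radius $r$ causes an error of order $\mu_0(B_r)/r\to0$. So $\mu_0$ is an integral 2-varifold in $\mathbb R^3$ with finite mass and energy $8\pi$.

Every neighbourhood of $0$ contains the image of all of $\Sigma$ outside a compact set, so it has infinite genus. The integral of the squared trace-free second fundamental form is conformally invariant, and it is infinite on that part of $\Sigma$ by periodicity. Thus $A$ is not square integrable near $0$. This proves the sharpness in Theorem 1.1. Since $\Theta(\mu_0,0)=2$, the density bound in Theorem 1.3 is sharp as well.

## Appendix A

**Theorem A.1** (Bi–Zhou [BZ1, Theorem 1.1]). *For each $\eta>0$ there is $\varepsilon>0$ with the following property. Let $\mu$ be an integral 2-varifold near $\overline B_1$ with $0\in M$, $\mu(\overline B_1)\le(1+\varepsilon)\pi$ and $\int_{\overline B_1}|H|^2d\mu\le\varepsilon^2$. Then there is a conformal $(1+\eta)$-bi-Lipschitz map $f:D_1\to M$ with $M\cap B_{1-\eta}\subset f(D_1)$ and $\|f-\iota\|_{W^{2,2}}\le\eta$, for a linear isometric embedding $\iota$.*

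**Theorem A.2** (White [Whi, Theorem 3.3]). *Suppose integral varifolds in an open set converge, with locally bounded first variations, to an integral varifold. If their associated flat chains mod 2 have no boundary, then the chain associated with the limit has no boundary.*

**Theorem A.3** (Reifenberg [Rei]; see also [DPT]). *Let $\eta$ be small, depending on $n$, and let $S\subset\mathbb R^n$ be closed with $x\in S$. Suppose that for all $x'\in S\cap B_{3r}(x)$ and $s\le3r$, the set $S$ is within Hausdorff distance $\eta s$ of a line through $x'$ in $B_s(x')$. Then a segment of length $3r$ centred at $x$ admits a topological embedding into $S$ that moves points by at most $C\eta r$ and whose image contains $S\cap B_r(x)$.*

**Theorem A.4** (Müller–Šverák [MS], in the form of [KL, Section 2.1]). *Let $f\in W^{2,2}_{\rm loc}(D_1;\mathbb R^n)$ be conformal, with induced metric $e^{2u}\delta_{ij}$ and $u\in L^\infty_{\rm loc}$. Assume $\int_{D_1}|A|^2e^{2u}\le2\pi$. Then there is $v$ such that $u-v$ is harmonic and*
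$$\|v\|_{L^\infty(D_1)}+\|\nabla v\|_{L^2(D_1)}\le C\int_{D_1}|A|^2e^{2u}.$$

## References

- [All] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).
- [AA] W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, *Invent. Math.* 34 (1976).
- [BZ1] Y. Bi and J. Zhou, Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition, arXiv:2212.03043.
- [BZ2] Y. Bi and J. Zhou, Optimal rigidity estimates for varifolds almost minimizing the Willmore energy, preprint (2024).
- [Bis] C. J. Bishop, Weil–Petersson curves, β-numbers, and minimal surfaces, *Ann. of Math.* 202 (2025).
- [CN] J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, *Ann. of Math.* 182 (2015).
- [CES] M. Colombo, N. Edelen and L. Spolaor, The singular set of minimal surfaces near polyhedral cones, *J. Differential Geom.* 120 (2022); arXiv:1709.09957.
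- [DPT] G. David, T. De Pauw and T. Toro, A generalization of Reifenberg's theorem in $\mathbb R^3$, *Geom. Funct. Anal.* 18 (2008).
- [Jon] P. W. Jones, Rectifiable sets and the traveling salesman problem, *Invent. Math.* 102 (1990).
- [KL] E. Kuwert and Y. Li, $W^{2,2}$-conformal immersions of a closed Riemann surface into $\mathbb R^n$, *Comm. Anal. Geom.* 20 (2012); arXiv:1007.3967.
- [KLS] E. Kuwert, Y. Li and R. Schätzle, The large genus limit of the infimum of the Willmore energy, *Amer. J. Math.* 132 (2010).
- [KS] E. Kuwert and R. Schätzle, Removability of point singularities of Willmore surfaces, *Ann. of Math.* 160 (2004).
- [LY] P. Li and S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, *Invent. Math.* 69 (1982).
- [MS] S. Müller and V. Šverák, On surfaces of finite total curvature, *J. Differential Geom.* 42 (1995).
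- [Rei] E. R. Reifenberg, Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type, *Acta Math.* 104 (1960).
- [RS] F. Rupp and C. Scharrer, Global regularity of integral 2-varifolds with square integrable mean curvature, arXiv:2404.12136.
- [Si1] L. Simon, Existence of surfaces minimizing the Willmore functional, *Comm. Anal. Geom.* 1 (1993).
- [Si2] L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, *J. Differential Geom.* 38 (1993).
- [Tao] T. Tao, Global regularity of wave maps I. Small critical Sobolev norm in high dimension, *Int. Math. Res. Not.* (2001).
- [Tay] J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, *Ann. of Math.* 103 (1976).
- [Whi] B. White, Currents and flat chains associated to varifolds, with an application to mean curvature flow, *Duke Math. J.* 148 (2009); arXiv:0805.2003.
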